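\documentclass[12pt,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[top=3cm,left=2.5cm,right=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\del}{\partial}
\newcommand{\ddc}{\text{dd}^c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
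\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Commuting pairs of endomorphisms of $\pr^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Ritt's theorem on commuting rational functions to holomorphic endomorphisms of $\pr^k$, for every $k$ and with no assumption on the degrees. The lifts to $\C^{k+1}$ of a commuting pair are direct sums of Latt\`es blocks and of one further block, on which the two maps have a common iterate or are quotients of monomial maps. We also show that the centralizer of an endomorphism is virtually cyclic, unless the map has a Latt\`es block or is a quotient of a monomial map.
\end{abstract}

\maketitle

\section{Introduction and main result}

The equation $f\circ g=g\circ f$ for rational functions of degree at least two was studied by Fatou \cite{fatou} and Julia \cite{julia}, and solved by Ritt \cite{ritt}: either $f$ and $g$ have a common iterate, or they are power, Chebyshev or Latt\`es maps. Eremenko \cite{eremenko} gave a dynamical proof. Pakovich \cite{pakovich} added that, outside these three families, the maps commuting with $f$ fall into finitely many classes modulo the iterates of $f$.

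For endomorphisms of $\pr^k$, what is known depends on whether the degrees are \emph{independent}, meaning that
\begin{equation*}
d_f^n\neq d_g^m\quad\text{for all } n,m\geq1.
\end{equation*}
Under this condition Dinh and Sibony \cite{ds:permutables} showed that $f$ and $g$ are induced by affine maps of $\C^k$. Ji, Song and Xie \cite{jsx} made that description algebraic, in terms of torus torsors over abelian varieties, and extended it to polarized endomorphisms. For dependent degrees, Kaufmann \cite{kaufmann} settled the case $k=2$: a pair with no common iterate consists of Latt\`es maps of $\pr^2$ or of homogeneous lifts of Latt\`es maps of $\pr^1$. For $k\geq3$ new examples appear \cite{ds:permutables}, and to our knowledge there has been no classification; see \cite{nie-zhao} and \cite{zhang:general} for recent accounts. Zhang proved that a general endomorphism commutes only with its iterates \cite{zhang:general}, and obtained finiteness results for centralizers of polynomial maps of $\C^2$ \cite{zhang:measure}.

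The purpose of this paper is to treat all dimensions and all degrees. A \emph{lift} of $f$ is a homogeneous polynomial map $F$ of $\C^{k+1}$ which induces $f$ and vanishes only at $0$. Commuting maps always have commuting lifts. We say that $F$ \emph{splits} along a decomposition
\begin{equation}\label{eq:decomposition}
\C^{k+1}=V_1\oplus\cdots\oplus V_r\oplus W
\end{equation}
if it permutes the $V_j$, preserves $W$, and satisfies
$$F(v_1+\cdots+v_r+w)=F(v_1)+\cdots+F(v_r)+F(w),\qquad v_j\in V_j,\ w\in W.$$
A polynomial self-map $H$ of an $m$-dimensional vector space $W$ is a \emph{monomial quotient} if $H\circ\Theta=\Theta\circ M$, where $\Theta:(\C^*)^m\to W$ is an algebraic morphism with finite fibers and $M$ is a self-map of $(\C^*)^m$ whose components are constant multiples of Laurent monomials. Lifts of power and Chebyshev maps are the basic examples.

\begin{theorem}\label{thm:main}
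Let $f$ and $g$ be commuting holomorphic endomorphisms of $\pr^k$ of degrees $d_f,d_g\geq2$, with commuting lifts $F$ and $G$. Then $F$ and $G$ split along a common decomposition \eqref{eq:decomposition}, with $r\geq0$, $\dim V_j\geq2$ and $\dim W\geq0$, such that:
\begin{enumerate}
\item Every iterate of $F$ or $G$ that preserves $V_j$ induces a Latt\`es map of $\pr(V_j)$.
\item If the degrees are dependent, then $F|_W$ and $G|_W$ have a common iterate.
\item If the degrees are independent, then $F|_W$ and $G|_W$ are monomial quotients, through the same map $\Theta$.
\end{enumerate}
\end{theorem}

Here an endomorphism of $\pr^m$ of degree $d$ is a \emph{Latt\`es map} if it is induced by an affine map of $\C^m$, with linear part $\sqrt d$ times a unitary map, through a ramified covering $\C^m\to\pr^m$ whose fibers are the orbits of a complex crystallographic group.

Thus, for dependent degrees, suitable iterates of $F$ and $G$ have the form
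$$F_1\oplus\cdots\oplus F_r\oplus H\qquad\text{and}\qquad G_1\oplus\cdots\oplus G_r\oplus H,$$
where $F_j,G_j$ are commuting lifts of Latt\`es maps. Conversely, any two such sums with blocks of one degree commute, whatever the lift $H$ is. If $f$ and $g$ have no common iterate, then $r\geq1$. For $k=2$ this leaves $(\dim V_1,\dim W)=(3,0)$ or $(2,1)$, which is Kaufmann's theorem. For $k=3$ it leaves $(4,0)$, $(3,1)$, $(2,2)$, and the sum of two Latt\`es planes. For independent degrees, Theorem \ref{thm:main} refines \cite{ds:permutables} and \cite{jsx} on $\pr^k$: the abelian and toric parts separate as a linear direct sum.

Call $V\subset\C^{k+1}$ a \emph{Latt\`es summand} of $f$ if $\dim V\geq2$ and some iterate of $F$ splits along a decomposition $V\oplus V'$ and induces a Latt\`es map of $\pr(V)$. We allow $V'=0$. The $V_j$ above will be exactly the Latt\`es summands of $f$. Our second result concerns maps with a common iterate, and extends Pakovich's theorem to $\pr^k$.

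\begin{theorem}\label{thm:centralizer}
Let $f$ be a holomorphic endomorphism of $\pr^k$ of degree at least $2$. Assume that $f$ has no Latt\`es summand and that its lift is not a monomial quotient. Then there are finitely many endomorphisms $g_1,\ldots,g_\ell$ such that every non-constant endomorphism commuting with $f$ equals $g_i\circ f^n$ for some $i$ and some $n\geq0$.
\end{theorem}

The proof starts, as in \cite{eremenko}, \cite{ds:permutables} and \cite{kaufmann}, from a Poincar\'e map at a common repelling point, where a commuting pair with no common iterate produces a continuous group of symmetries. Instead of discussing the dimension of the resulting lamination, we study the Lie algebra of all holomorphic vector fields preserving the Green function. We show that at a well-chosen point of the Julia set it is an extension of a compact Lie algebra by a nilpotent one, $\fn$ (Proposition \ref{prop:killing}). This is an infinitesimal counterpart of Levin's theorem on local symmetries of Julia sets \cite{levin}.

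The algebra $\fn$ then continues analytically to a local system on a Zariski open set. Because $\pr^k$ is simply connected, its monodromy is generated by reflections, each of which moves a subspace of $\fn$ of real dimension $1$ or $2$. A reflection of the second kind yields a Heisenberg algebra, like those met in \cite{dinh:lattes}, \cite{ds:permutables} and \cite{kaufmann}, and we prove that its center gives the projection onto a Latt\`es summand (Section \ref{sec:summands}). When all the reflections are of the first kind, we obtain a common iterate or a monomial quotient (Section \ref{sec:nosummand}).

\section{Endomorphisms of $\pr^k$: background}

We refer to \cite{ds:cime} for the following facts. Let $f$ be an endomorphism of $\pr^k$ of degree $d\geq2$, let $F$ be a lift, and let $\pi:\C^{k+1}\setminus\{0\}\to\pr^k$ be the projection. The \emph{Green function} $U=\lim d^{-n}\log\|F^n\|$ is p.s.h., continuous outside $0$, and satisfies
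$$U(\lambda v)=U(v)+\log|\lambda|,\qquad U\circ F=d\cdot U,\qquad U=\log\|\cdot\|+O(1).$$
The \emph{Green current} $T$ is defined by $\pi^*T=\ddc U$. Every positive closed $(1,1)$-current $R$ with bounded potentials and $f^*R=d\cdot R$ is a multiple of $T$. The measure $\mu=T^k$ does not charge pluripolar sets. We denote its support by $J$.

\begin{theorem}[\cite{bd:exposants}, \cite{bd:mesure}, \cite{ds:cime}]\label{thm:equidistribution}
The repelling periodic points that lie in $J$ are dense in $J$. There is a proper algebraic set $\mathcal E$ with $f^{-1}(\mathcal E)=\mathcal E$ such that $d^{-kn}(f^n)^*\delta_a\to\mu$ for all $a\notin\mathcal E$.
\end{theorem}

Let $\mathcal P$ be the union of $\mathcal E$ and of the critical values of all the iterates of $f$. It is a countable union of proper algebraic sets. Part (1) below follows from the lemma in \cite[\S1]{bd:mesure}, applied to a thin disc around the arc. Part (2) is \cite[Proposition 3.1]{dnt}, combined with Siu's theorem on Lelong numbers.

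\begin{proposition}\label{prop:branches}
Let $\varepsilon>0$.
\begin{enumerate}
\item If a compact circular arc in a projective line avoids $\mathcal P$, then all but $o(d^{kn})$ of its $d^{kn}$ lifts by $f^n$ have diameter less than $\varepsilon$.
\item There is a proper algebraic set $Y_\varepsilon$ such that every point outside $Y_\varepsilon$ is the center of a ball on which each $f^n$ has at least $(1-\varepsilon)d^{kn}$ inverse branches, with diameters tending uniformly to $0$ as $n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:periodicD}
Let $D$ be an irreducible hypersurface with $f(D)=D$. The smooth points of $D$ that are repelling periodic points of $f|_D$ are Zariski dense in $D$.
\end{proposition}

This is trivial if $k=1$. Otherwise $f|_D$ induces on a desingularization of $D$ a meromorphic map with dynamical degrees $1,d,\ldots,d^{k-1}$. By \cite[Theorem 1.1]{dnt}, its repelling periodic points equidistribute towards a measure that does not charge proper analytic sets.

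\subsection*{Commuting pairs}
Let $\mathcal S$ be the semigroup of lifts $G$ of endomorphisms $g$ of degree $d_g\geq1$ such that $U\circ G=d_gU$. For $G\in\mathcal S$ we have $g^{-1}(J)=J$, and $U$ is the Green function of $G$ if $d_g\geq2$. The next lemma is standard, see \cite{ds:permutables}.

\begin{lemma}\label{lemma:commuting}
If $g$ commutes with $f$, then it has a lift $G$ commuting with $F$. Any such lift belongs to $\mathcal S$, and every periodic point of $F\circ G$ is periodic for $F$ and for $G$.
\end{lemma}

\begin{proof}
Any lift satisfies $F\circ G=c\,G\circ F$, and $\lambda G$ commutes with $F$ when $c\lambda^{d-1}=1$. For a commuting lift, $U\circ G=\lim d^{-n}\log\|G\circ F^n\|=d_gU$. Finally, $F$ and $G$ act on the finite set of fixed points of $(F\circ G)^n$. Their composition acts bijectively, hence so does each of them.
\end{proof}

\subsection*{Latt\`es maps}
We will recognize these maps by their Green current.

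\begin{theorem}[Berteloot--Loeb \cite{berteloot-loeb}]\label{thm:BL}
If $T$ is smooth and strictly positive on some nonempty open set, then $f$ is a Latt\`es map. Conversely, the Green current of a Latt\`es map is a flat K\"ahler form outside a proper algebraic set.
\end{theorem}

\section{Poincar\'e maps and weights}\label{sec:poincare}

Let $p\in J$ be a repelling fixed point of $f$ with multipliers $\lambda_1,\ldots,\lambda_k$, and let $\hat p$ be a fixed point of $F$ over $p$. On $X=\C^k\times\C$, with coordinates $x=(z,s)$, we give $z_j$ the \emph{weight} $w_j=\log|\lambda_j|/\log d>0$ and $s$ the weight $1$. The fields $\del_{z_j}$ and $\del_s$ get the opposite weights. Let $\mathcal H$ be the linear algebraic group of polynomial automorphisms of $X$ that preserve weights.

\begin{proposition}\label{prop:poincare}
There are $\Lambda\in\mathcal H$, of the form $\Lambda(z,s)=(\Lambda_0(z),d\cdot s+a(z))$, and a holomorphic map $\varphi:X\to\C^{k+1}\setminus\{0\}$, of the form $\varphi(z,s)=e^s\Phi(z)$, such that $\varphi(0)=\hat p$, $D\varphi(0)$ is invertible, and $F\circ\varphi=\varphi\circ\Lambda$. The eigenvalues of $\Lambda^*$ on polynomials, or on polynomial vector fields, of weight $w$ have modulus $d^w$. The fibers of $\varphi$ are discrete, and the image of $\psi=\pi\circ\Phi$ contains $\pr^k\setminus\mathcal E$.
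\end{proposition}

\begin{proof}
Let $\Lambda_0$ be the Poincar\'e--Dulac normal form of $f$ at $p$. It contains only resonant monomials, so it preserves weights. A local section $\Phi$ of $\pi$ through $\hat p$ satisfies $F\circ\Phi=e^a\,\Phi\circ\Lambda_0$ with $a(0)=0$. Replacing $\Phi$ by $e^b\Phi$ subtracts $b\circ\Lambda_0-d\cdot b$ from $a$. This operator is invertible on polynomials of any weight $w\neq1$. On germs $a'$ vanishing to high order it has the inverse $\sum_{n\geq0}d^na'\circ\Lambda_0^{-n-1}$. So we may assume that $a$ has weight $1$. The eigenvalues of $\Lambda^*$ can be read from the linear part of $\Lambda$. In particular $\Lambda^{-n}\to0$ locally uniformly, and $\varphi=F^n\circ\varphi\circ\Lambda^{-n}$ extends $\varphi$ to $X$. The last assertions follow from this formula and Theorem \ref{thm:equidistribution}.
\end{proof}

Set $u=U\circ\varphi$, so that $u\circ\Lambda=d\cdot u$. Set $J^*=(\pi\circ\varphi)^{-1}(J)$; this is the support of $(\ddc u)^k$. A point of $X$ is \emph{regular} if $\varphi$ is locally invertible there. Passing to an iterate of $F$ changes neither $\varphi$, $u$ nor the weights.

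\begin{lemma}\label{lemma:normal}
\begin{enumerate}
\item An entire curve in $X$ on which $u$ is bounded above is constant.
\item Let $x\in X$ and $c_0>0$. The holomorphic maps $\sigma:X\to X$ with $\sigma(x)=x$ and $u\circ\sigma=cu$ for some $0<c\leq c_0$ are uniformly bounded on a neighborhood of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\log\|\varphi\|=u+O(1)$, so (1) follows from Liouville's theorem and the discreteness of the fibers. For (2), choose a ball $B$ around $x$ with $\varphi(x)\notin\varphi(\del B)$. The maps $\varphi\circ\sigma$ are locally uniformly bounded, hence equicontinuous. They therefore all avoid $\varphi(\del B)$ on a smaller ball $B'$ around $x$, and $\sigma(B')\subset B$.
\end{proof}

Let $\mathcal D$ be the closed subgroup of those $\sigma\in\mathcal H$ for which $u\circ\sigma=c(\sigma)u$ and $\sigma_*\del_s=c(\sigma)\del_s$, for some $c(\sigma)>0$. Applying the lemma to $\sigma$ and $\sigma^{-1}$ gives the following.

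\begin{corollary}\label{cor:proper}
The homomorphism $c:\mathcal D\to\R_{>0}$ is proper. In particular its kernel $K$ is a compact Lie group.
\end{corollary}

\begin{lemma}\label{lemma:liftG}
Let $G$ be a lift that commutes with $F$, fixes $\hat p$ and is locally invertible there. Then $G\circ\varphi=\varphi\circ\Lambda_G$, where $\Lambda_G\in\mathcal D$ commutes with $\Lambda$ and $c(\Lambda_G)=d_g$.
\end{lemma}

\begin{proof}
The germ $\Lambda_G=\varphi^{-1}\circ G\circ\varphi$ commutes with $\Lambda$, so it preserves the generalized eigenspaces of $\Lambda^*$ on power series. Hence it preserves weights, and so does its inverse. The rest follows by analytic continuation and Lemma \ref{lemma:commuting}.
\end{proof}

\section{Infinitesimal symmetries of the Green function}

We write $e^{t\xi}$, $t\in\C$, for the local flow of a holomorphic vector field $\xi$.

\begin{definition}
A \emph{Killing field} over an open set $O\subset\pr^k$ is a holomorphic vector field $\xi$ on $\pi^{-1}(O)$, invariant under scalar multiplication, such that $U\circ e^{t\xi}=U$ for small real $t$. A Killing field on an open subset of $X$ is a holomorphic vector field, with coefficients independent of $s$, whose real flow preserves $u$.
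\end{definition}

Killing fields form real Lie algebras and are stable under locally uniform limits. They are transported by $\Lambda$, by $\varphi$ and by the elements of $\mathcal S$, wherever these maps are locally invertible. The function $U(e^{t\xi}v)$ is subharmonic in $t$ and independent of $\re t$, so it is \emph{convex in $\im t$}. We denote by $\mathcal K_a$ the algebra of germs of Killing fields at $a\in\pr^k$.

Given $p$ as in Section \ref{sec:poincare}, let $\fg_w$ be the space of polynomial Killing fields on $X$ of weight $w$, and set
$$\fg=\bigoplus_w\fg_w,\qquad \fn=\bigoplus_{w<0}\fg_w,\qquad\fk=\fg_0.$$
Then $\fk$ is the Lie algebra of $K$, and $\fn$ is a finite dimensional nilpotent algebra containing $i\del_s$. A polynomial field with only non-positive weights preserves the finite dimensional spaces of polynomials of bounded weight, so it is complete. Moreover $e^\nu x$ is polynomial in $(\nu,x)\in(\fn+i\fn)\times X$. We write $\fg(x)$ and $\fn(x)$ for the real spaces of values at $x$. The goal of this section is the following result.

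\begin{proposition}\label{prop:killing}
There is a repelling periodic point $p\in J$ such that, after replacing $f$ by an iterate fixing $p$:
\begin{enumerate}
\item We have $\fg=\fn\oplus\fk$, and no nonzero element of $\fk$ acts nilpotently on $\fn$. In particular $\fn$ is the set of $\ad$-nilpotent elements of $\fg$.
\item At each regular point $x\in J^*$, every germ of a Killing field belongs to $\fg$, and $\fg(x)=\fn(x)$.
\end{enumerate}
\end{proposition}

We need four lemmas. The first two hold for any $p$.

\begin{lemma}\label{lemma:components}
The weighted homogeneous components of a germ of a Killing field at $0\in X$ belong to $\fg$.
\end{lemma}

\begin{proof}
The weights form a discrete set bounded below, so by induction it suffices to treat the lowest component $\xi_w$ of a germ $\xi$. Put $A=\Lambda_*$. For small $\varepsilon>0$ we have $A^n(\xi-\xi_w)=O(d^{-(w+2\varepsilon)n})$ locally uniformly on $X$. This is clear for each homogeneous component. For a remainder vanishing to high order, it holds because $\Lambda^{-n}$ contracts exponentially while $D\Lambda^n$ grows at most exponentially. On fields of weight $w$ we can write $A^{-n}=P_n(A)$, where the $P_n$ are real polynomials of bounded degree with coefficients $O(d^{(w+\varepsilon)n})$. The Killing fields $P_n(A)A^n\xi$ then converge to $\xi_w$ locally uniformly on $X$.
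\end{proof}

\begin{lemma}\label{lemma:free}
\begin{enumerate}
\item A nonzero Killing field on $X$ whose flow is polynomial in $t$ has no zero. This applies to the nonzero elements of $\fn$.
\item If $\xi,\eta\in\fn$ commute and $\xi+i\eta$ has a zero, then $\xi=\eta=0$. In particular the sum $\fn_\C=\fn+i\fn$ is direct.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi(x)=0$, then the maps $e^{t\xi}$, $t\in\R$, are bounded near $x$ by Lemma \ref{lemma:normal}. If they are polynomial in $t$, they are constant in $t$. This proves (1). If $\xi+i\eta$ vanishes at $x$, then $e^{(a+ib)\xi}x=e^{a\xi+b\eta}x$ for real $a,b$. So $u$ is constant on this entire curve, and $\xi(x)=\eta(x)=0$. Now apply (1).
\end{proof}

Let $\rho(a)$ be the real dimension of the space of values of $\mathcal K_a$ at a point over $a$. This function is lower semicontinuous, so its maximum on $J$ is attained on an open subset of $J$, hence at some repelling periodic points. Call these points \emph{admissible}, and assume in the next two lemmas that $p$ is admissible. Fields of weight $w\geq0$ vanish at $0$, so $\rho(p)=\dim\fn$ by the previous lemmas. As $\dim\fn(x)=\dim\fn$ everywhere, maximality gives
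\begin{equation}\label{eq:tangent}
\fg(x)=\fn(x)\quad\text{for every regular }x\in J^*.
\end{equation}

\begin{lemma}\label{lemma:nilpotent}
Let $\xi\in\fg_w$ with $w\geq0$. If $\ad\xi$ preserves $\fn$ and is nilpotent on it, then $\xi=0$.
\end{lemma}

\begin{proof}
The algebra $\R\xi+\fn$ is solvable and spanned by $\ad$-nilpotent elements, so it is nilpotent. For $x\in J^*$ regular, use \eqref{eq:tangent} to choose $\xi'\in\xi+\fn$ vanishing at $x$. The Campbell--Hausdorff formula gives, for small real $t$,
$$e^{t\xi}x=e^{t\xi}e^{-t\xi'}x=e^{\nu(t)}x,$$
where $\nu(t)\in\fn$ is a polynomial in $t$ of bounded degree. So $e^{t\xi}x$ is a polynomial in $t$ of degree less than some $m$ independent of $x$. The polynomials $\xi^mz_j$ and $\xi^ms$ therefore vanish at the regular points of $J^*$, and hence identically. Thus the flow of $\xi$ is polynomial in $t$. Since $\xi(0)=0$, Lemma \ref{lemma:free} gives $\xi=0$.
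\end{proof}

The next lemma is a weighted version of the vanishing of the first prolongation of $\mathfrak{so}(n)$; compare \cite{morimoto} for Carnot algebras.

\begin{lemma}\label{lemma:positive}
We have $\fg_w=0$ for all $w>0$.
\end{lemma}

\begin{proof}
Suppose not, and let $a>0$ be minimal with $\fg_a\neq0$. Fix a $K$-invariant scalar product on $\fn$ for which the $\fg_w$ are orthogonal. We use the following operators on $\fn$. For $\xi\in\fg_a$, let $A_\xi$ be $\ad\xi$ followed by the projection $\fg\to\fn$. For $\eta\in\fg_{-a}$ and $\kappa\in\fk$, let $B_\eta=\ad\eta$ and $C_\kappa=\ad\kappa$. Let $D$ be multiplication by $w$ on $\fg_w$. Note that $C_\kappa$ is skew-symmetric on each $\fg_w$.

By minimality, $[\xi,\fg_w]=0$ for $-a<w<0$. The Jacobi identity then reads
\begin{equation}\label{eq:jacobi}
C_{[\xi,\eta]}=[A_\xi,B_\eta]+R,
\end{equation}
where $R\nu=[[\xi,\nu],\eta]$ for $\nu\in\fg_{-a}$, and $R=0$ on the other weight spaces. Taking traces gives $\tr R=0$, so $\tr(DR)=0$. Multiply \eqref{eq:jacobi} by $D$ and take traces again. Since $[D,A_\xi]=aA_\xi$, we find $\tr(A_\xi B_\eta)=0$ for all $\xi$ and $\eta$. Hence $\tr(C_\kappa[A_\xi,B_\eta])=\tr(A_{[\kappa,\xi]}B_\eta)=0$, and
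$$\tr(C_\kappa C_{[\xi,\eta]})=\tr(C_\kappa R)\quad\text{for all }\kappa\in\fk.$$

Fix $\xi\in\fg_a$ and an orthonormal basis $(e_i)$ of $\fg_{-a}$, and put $C_i=C_{[\xi,e_i]}$. Take $\eta=e_i$ and $\kappa=[\xi,e_i]$ above, and sum over $i$. With Hilbert--Schmidt norms we obtain
$$\sum_i\|C_i\|^2=\sum_{i,j}\langle C_ie_j,C_je_i\rangle=\sum_{i,j}|C_ie_j|^2-\frac12\sum_{i,j}|C_ie_j-C_je_i|^2.$$
As $\|C_i\|^2\geq\sum_j|C_ie_j|^2$, each $C_i$ vanishes on the orthogonal complement of $\fg_{-a}$, and $C_ie_j=C_je_i$. The tensor $\langle C_ie_j,e_l\rangle$ is then symmetric in $(i,j)$ and skew in $(j,l)$, so it is zero. Thus $C_i=0$, and $[\xi,e_i]=0$ by Lemma \ref{lemma:nilpotent}. It follows that $\ad\xi$ preserves $\fn$. It raises weights, so Lemma \ref{lemma:nilpotent} gives $\xi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:killing}]
At an admissible point, (1) holds by the last two lemmas, and $\mathcal K_p\simeq\fg$ by Lemma \ref{lemma:components}. Since $\fk$ acts faithfully on $\fn$, we have $\dim\mathcal K_p\leq\rho(p)+\rho(p)^2$. Choose an admissible $p$ with $\dim\mathcal K_p$ maximal.

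Let $\xi$ be a Killing field on a small connected neighborhood of a regular point $x\in J^*$. This neighborhood contains a point lying over a repelling periodic point $q\in J$, and $\varphi$ embeds $\fg$ in $\mathcal K_q$. By Lemma \ref{lemma:free}, $\rho(q)\geq\dim\fn$, so $q$ is admissible. The embedding is therefore onto, and $\xi\in\fg$. Together with \eqref{eq:tangent} this proves (2).
\end{proof}

\section{Monodromy of the Killing fields}

From now on $p$ is as in Proposition \ref{prop:killing}. A \emph{local system} of vector fields is a sheaf given on small balls by a finite dimensional real space of holomorphic vector fields. On a connected manifold, two local systems with the same stalk at one point coincide.

\begin{proposition}\label{prop:localsystem}
There are a hypersurface $Y\supset\mathcal E$ and a local system $\mathcal G$ of Killing fields over $\Omega=\pr^k\setminus Y$ such that:
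\begin{enumerate}
\item $\mathcal G_a=\mathcal K_a$ for $\mu$-almost every $a$.
\item The set $X'$ of regular points over $\Omega$ maps onto $\Omega$, and $\varphi^*\mathcal G=\fg$ on $X'$.
\item For every $G\in\mathcal S$ we have $G^*\mathcal G=\mathcal G$ over a dense Zariski open set.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O$ be a small ball around $p$ with $\mu(\del O)=0$, and put $m=\mu(O)>0$. We view $\fg$ as an algebra of Killing fields over $O$. Let $a\notin\mathcal P$. Each of the $(m+o(1))d^{kn}$ points of $f^{-n}(a)\cap O$ determines a subalgebra of $\mathcal K_a$, by pushing $\fg$ forward. We claim that all but $o(d^{kn})$ of them determine one subalgebra $\mathcal G_a$, independent of $n$.

If $a\in J$, they all give $\mathcal K_a$, by Proposition \ref{prop:killing}. In general, pick $b\in J\setminus\mathcal P$. The line through $a$ and $b$ meets $\mathcal P$ in a countable set, so it contains a circular arc from $a$ to $b$ avoiding $\mathcal P$. By Proposition \ref{prop:branches}(1) and Theorem \ref{thm:equidistribution}, all but $o(d^{kn})$ of the lifts of this arc that start in $O$ stay in $O$. Each of those determines at $a$ the analytic continuation of $\mathcal K_b$ along the arc. This proves the claim.

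Let $Y$ be a hypersurface containing $\mathcal E\cup Y_{m/2}$. Every point of $\Omega$ is the center of a ball $B$ that is mapped into $O$ by at least $(m/2-o(1))d^{kn}$ inverse branches of $f^n$. Given $a,a'\in B\setminus\mathcal P$, for large $n$ one of these branches determines both $\mathcal G_a$ and $\mathcal G_{a'}$. So the $\mathcal G_a$, $a\in B\setminus\mathcal P$, are the germs of a single algebra of Killing fields over $B$. These algebras glue to a local system satisfying (1). The same branches show that $X'$ maps onto $\Omega$. The identities in (2) and (3) hold at suitable points over $J$, by (1) and Proposition \ref{prop:killing}. They hold everywhere by connectedness.
\end{proof}

By (1), $\mathcal G$ depends only on $U$, up to shrinking $\Omega$. So does the local system $\mathcal N\subset\mathcal G$ of $\ad$-nilpotent elements, which satisfies $\varphi^*\mathcal N=\fn$.

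A \emph{deck germ} is a germ of biholomorphism $\tau$ between two points of $X'$ with $\varphi\circ\tau=\varphi$. It induces an automorphism $\tau^*$ of $\fg$, and the identity principle in $t$ gives
\begin{equation}\label{eq:deck}
\varphi\circ e^{t\xi}\circ\tau=\varphi\circ e^{t\tau^*\xi}\qquad(\xi\in\fg,\ t\in\C).
\end{equation}
The $\tau^*$ are the transition maps of $\mathcal G$ in the trivializations given by local inverses of $\varphi$. Each one is also the monodromy along the image of a path in $X'$. They therefore generate the \emph{monodromy group} $\Pi\subset\operatorname{Aut}(\fg)$. Since $\pr^k$ is simply connected, $\Pi$ is also generated by the conjugates of the monodromies along small loops around the components $D$ of $Y$. We examine these in turn.

\subsection{Non-exceptional components}
Suppose that $D\not\subset\mathcal E$. Then $\psi^{-1}(D)$ is a nonempty hypersurface. Near a generic point of it, $\psi$ has the form $(t_1^e,t_2,\ldots,t_k)$ in suitable coordinates. If $e=1$, the monodromy around $D$ is trivial. Otherwise, the rotation of $t_1$ by the angle $2\pi/e$ lifts to a germ $\tau$ of order $e$ with $\varphi\circ\tau=\varphi$. It fixes pointwise a connected piece of hypersurface $M\subset X$, and the monodromy around $D$ is $\tau^*$. We call $\tau$ a \emph{reflection} with \emph{mirror} $M$, and we put
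$$\fm_\tau=(\tau^*-1)\fn.$$
At $x\in M$, the values of $\fm_\tau$ lie in the complex eigenline of $D\tau(x)$ transverse to $M$. Lemma \ref{lemma:free} thus gives $\dim_\R\fm_\tau\leq2$.

\begin{lemma}\label{lemma:reflection}
A reflection acts trivially on $[\fn,\fn]$.
\end{lemma}

\begin{proof}
Suppose that $\tau^*$ is nontrivial on $[\fn,\fn]$. It has finite order and $\fn$ is nilpotent, so it is also nontrivial on $\fn/[\fn,\fn]$. Since $\dim\fm_\tau\leq2$, it moves exactly a line in each of these spaces. Hence $\tau^*$ is an involution of $\fn$, and $\fn=\fn^+\oplus\fm_\tau$ with $\fn^+$ the fixed subalgebra and $\dim\fm_\tau=2$. Moreover $[\fn^+,\fm_\tau]=[\fn,\fn]\cap\fm_\tau\neq0$. So there are $\nu\in\fn^+$ and a basis $\xi,\eta$ of $\fm_\tau$ with $[\nu,\xi]=\eta$ and $[\nu,\eta]=0$. For some $c\in\C$, the field $\xi-c\eta$ vanishes at a point of the mirror. Then $(e^{c\nu})^*(\xi-c\eta)=\xi$ has a zero, contrary to Lemma \ref{lemma:free}.
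\end{proof}

\subsection{Exceptional components}
We first need to control the size of the monodromy.

\begin{lemma}\label{lemma:growth}
\begin{enumerate}
\item The operators $d^{-n}\Lambda_*^n$, $n\geq0$, are uniformly bounded on $\fn$.
\item For every $\beta\in\Pi$, the spectral radius of $\Lambda^*\circ\beta$ on $\fn$ is less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in X$ and $\nu\in\fn$ put $m_x(\nu)=\max\{u(e^{i\nu}x),u(e^{-i\nu}x)\}$. Then
\begin{equation}\label{eq:m}
m_{\Lambda x}(\Lambda_*\nu)=d\cdot m_x(\nu).
\end{equation}
The function $t\mapsto m_0(t\nu)$ is convex, even and zero at $0$. Suppose that $m_0(\nu)=0$ with $\nu\neq0$. Then $m_0$ vanishes on the segments $[0,\Lambda_*^n\nu]$, whose lengths tend to infinity, and hence on a line $\R\nu'$. So $u\leq0$ on the entire curve $e^{t\nu'}0$, which contradicts Lemmas \ref{lemma:normal} and \ref{lemma:free}. Thus $m_0>0$ outside $0$. By convexity, $m_0(\nu)\geq c\|\nu\|$ for $\|\nu\|\geq1$, with $c>0$. Together with \eqref{eq:m} this gives (1).

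Write $\nu=\Lambda_*^n\nu'$ with $\nu'$ in a fixed compact subset of $\fn\setminus\{0\}$. Then \eqref{eq:m} shows that $m_x(\nu)/m_0(\nu)\to1$ as $\nu\to\infty$, for each $x$. For a deck germ, \eqref{eq:deck} gives $m_{\tau x}(\nu)=m_x(\tau^*\nu)$. Hence $m_0(\beta\nu)/m_0(\nu)\to1$ for every $\beta\in\Pi$. The operator $B=\Lambda^*\circ\beta$ therefore satisfies $m_0(B\nu)\leq\frac23m_0(\nu)+C$. All its orbits eventually remain in one bounded set, and by linearity they tend to $0$.
\end{proof}

\begin{lemma}\label{lemma:exceptional}
Let $D\subset\mathcal E$ be a component of $Y$. There is a point $q\in D$, smooth on $Y$, near which all sections of $\mathcal N$ are single-valued and extend holomorphically across $D$.
\end{lemma}

\begin{proof}
The map $f$ permutes the hypersurfaces contained in $\mathcal E$. After passing to an iterate we have $f^{-1}(D)=D$, so a reduced equation $Q$ of $D$ satisfies $Q\circ F=cQ^d$. By Proposition \ref{prop:periodicD}, we may also assume that $f|_D$ has a repelling fixed point $q$ that is smooth on $Y$.

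Choose a local section $\varsigma$ of $\pi$ and coordinates $(y,w)$ centered at $q$ with $w=Q\circ\varsigma$. In the covering coordinates $(y,t,s)\mapsto e^s\varsigma(y,e^t)$, the map $F$ lifts to
$$\widetilde F(y,t,s)=\big(A(y,e^t),\ d\cdot t+a_1(y,e^t),\ d\cdot s+a_2(y,e^t)\big),$$
with $A,a_1,a_2$ holomorphic near $0$. Its Jacobian matrix is a holomorphic function of $(y,e^t)$, invertible at $0$. Fix small domains $\Delta'\subset\Delta$ of the form $\{\|y\|<r,\ \re t<-R\}$ with $\widetilde F(\Delta')\subset\Delta$. The sections of $\mathcal N$ on $\Delta$ form a vector space $\mathsf N\simeq\fn$. Let $B$ and $M$ be its automorphisms given by pulling back by $\widetilde F$ and by $t\mapsto t+2\pi i$. In a trivialization given by $\varphi$ we have $B=\Lambda^*\circ\beta$ with $\beta\in\Pi$. Hence $\varepsilon_n=\|B^n\|\to0$ by Lemma \ref{lemma:growth}.

\textbf{Claim.} The coefficients of any $\xi\in\mathsf N$ in the frame $\del_y,\del_t,\del_s$ are $o(|t|)$ as $\re t\to-\infty$, uniformly for $y$ small and $\im t$ bounded.

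The map $(y,w)\mapsto(A,we^{a_1/d})$ is invertible near $0$, and $A(\cdot,0)$ expands a suitable norm. So for small $r_0$, each point with $\|y\|\leq r_0$ and $\re t$ sufficiently negative has a preimage in $\Delta'$ with $\|y'\|\leq r_0$ and $t'=t/d+O(1)$. We iterate this and use the invariance of $\xi$ in $s$. It is then enough to estimate $\xi$ at the points $v=F^n(v')$ so obtained, where $v'$ stays in a fixed compact subset of $\Delta'$ and $d^n$ is comparable to $|t|$. There we have $\xi(v)=DF^n(v')\,\eta(v')$ with $\eta=B^n\xi$.

The curve $\gamma(\lambda)=e^{\lambda\eta}v'$ is defined, and stays in a fixed compact set, for $|\lambda|\leq c_0/\varepsilon_n$. As $U\circ\gamma$ is a convex function of $\im\lambda$, it is at most $U(v')+C\varepsilon_n|\lambda|$. Hence $\|F^n(\gamma(\lambda))\|\leq C'\|v\|$ for $|\lambda|\leq c_0/(d^n\varepsilon_n)$. Cauchy's estimate gives $\|\xi(v)\|=O(d^n\varepsilon_n)\|v\|$, which bounds $\xi y$ and $\xi s$. Finally,
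$$\xi t+(\deg Q)\,\xi s=\frac{\xi Q}{Q}(v)=d^n\,\frac{\eta Q}{Q}(v')=O(d^n\varepsilon_n).$$
This proves the claim.

We have $MB=BM^d$, so the eigenvalues of $M$ are roots of unity. Write $M^m=\exp L$ with $m\geq1$ and $L$ nilpotent, and put $\theta=t/(2\pi im)$. For $\xi\in\mathsf N$, the field $\xi^\circ=\sum_j(-\theta)^jL^j\xi/j!$ has period $2\pi im$ in $t$. By the claim, its coefficients extend to holomorphic functions of $(y,e^{t/m})$ near $0$. Moreover
\begin{equation}\label{eq:expansion}
\xi=\sum_j\frac{\theta^j}{j!}(L^j\xi)^\circ .
\end{equation}
By the claim again, $(L^j\xi)^\circ$ vanishes on $\{e^{t/m}=0\}$ for $j\geq1$.

Let $\mathsf N_\alpha$ be the space of sections that are $O(e^{\alpha\re t})$ on half-strips, for $y$ near $0$. We have just seen that $M\xi-\xi\in\mathsf N_\alpha$ for some $\alpha>0$. By \eqref{eq:expansion} the decreasing spaces $\mathsf N_\alpha$ have zero intersection, so they vanish for large $\alpha$. But $B$ is injective and maps $\mathsf N_\alpha$ into $\mathsf N_{d\alpha}$. Hence $\mathsf N_\alpha=0$ for all $\alpha>0$. Therefore $M$ is the identity. We may then take $m=1$ and $L=0$, and $\xi=\xi^\circ$ extends across $D$ because $\del_t=w\del_w$.
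\end{proof}

\subsection{Invariant fields}
Let $\ft\subset\fn$ be the subalgebra fixed by $\Pi$.

\begin{proposition}\label{prop:t}
\begin{enumerate}
\item The action of $\Pi$ on $\fn$ is generated by conjugates of reflections.
\item The elements of $\ft$ are the pull-backs of linear vector fields on $\C^{k+1}$, which are simultaneously diagonalizable with imaginary eigenvalues.
\item For $G\in\mathcal S$, the maps $d_gG^*$ preserve $\ft$ and belong to one finite subgroup of $\operatorname{GL}(\ft)$.
\item We have $[\fn,\fn]\subset\ft$ and $[\fn,\ft]=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lemma:exceptional} gives (1), and then Lemma \ref{lemma:reflection} gives $[\fn,\fn]\subset\ft$.

An element $\zeta\in\ft$ defines a section of $\mathcal N$ over $\Omega$. Its value at $\varphi(x)$ is $D\varphi(x)\zeta(x)$, so it is locally bounded outside $\mathcal E$. With Lemma \ref{lemma:exceptional}, it extends across an open piece of each component of $Y$. By Hartogs' theorem it extends to $\C^{k+1}$. Being invariant under scalars, it is linear. The linear maps preserving $U$ form a compact group and $\ft$ is nilpotent, so $\ft$ is abelian. This gives (2).

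Write $\C^{k+1}=\bigoplus E_\chi$, where $\zeta\in\ft$ acts on $E_\chi\neq0$ by $i\chi(\zeta)$. The linear forms $\chi$ span $\ft^*$. By Proposition \ref{prop:localsystem}, $G^*$ is an automorphism of $\ft$, and
\begin{equation}\label{eq:equivariance}
G\circ e^{tG^*\zeta}=e^{t\zeta}\circ G\qquad(t\in\C).
\end{equation}
By homogeneity, $G$ maps $E_\chi\setminus\{0\}$ into $E_{\chi'}\setminus\{0\}$, where $\chi'=\chi\circ(d_gG^*)$. So $d_gG^*$ permutes the forms $\chi$, which gives (3). Applied to $F$, this shows that $\ft\subset\fg_{-1}$. Then $[\fn,\ft]$ lies in $\fg_{-1}$ and has only weights less than $-1$, so it is zero.
\end{proof}

We identify the elements of $\ft$ with the corresponding matrices.

\section{Latt\`es summands}\label{sec:summands}

\begin{definition}
A nonzero $\zeta\in\ft$ is a \emph{Heisenberg element} if $h\zeta\in\fn_\C$ for some non-constant holomorphic function $h$ on $X$.
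\end{definition}

Since $\zeta$ has no zero on $X$, it is enough to find such an $h$ on a small open set. The notion thus depends only on $\mathcal N$, hence only on $U$, and it is preserved by $G^*$ for $G\in\mathcal S$.

\begin{lemma}\label{lemma:complexreflection}
If $\dim\fm_\tau=2$ for some reflection $\tau$, then there is a Heisenberg element.
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be a basis of $\fm_\tau$. The algebraic set $\{\xi\wedge\eta=0\}$ contains the mirror $M$. On this set $\eta=c\xi$ for a regular function $c$, because $\xi$ has no zero. By Lemma \ref{lemma:free}(1), $c$ takes no real value, so it is constant on each irreducible component. After a real change of basis we may then assume that $\xi+i\eta=0$ on $M$. By Lemma \ref{lemma:free}(2), $\zeta=[\xi,\eta]$ is nonzero. It belongs to $\ft$ and is central in $\fn$.

The field $\xi$ is transverse to $M$, so near $M$ there is a function $h$ with $h|_M=0$ and $\xi h=1$. The field $\xi+i\eta-ih\zeta$ commutes with $\xi$ and vanishes on $M$. Hence it is zero.
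\end{proof}

\begin{proposition}\label{prop:heisenberg}
The Heisenberg elements are exactly the nonzero real multiples of the matrices $iP$, where $P$ is the projection onto $V$ along $V'$, for a decomposition $V\oplus V'$ as in the definition of a Latt\`es summand.
\end{proposition}

\begin{proof}
Let $P$ be such a projection. Then $U=\max\{U\circ P,U\circ(1-P)\}$. By Theorem \ref{thm:BL}, near a generic point of $V$ there are coordinates $(h,t)$ in which $\del_t$ is the Euler field of $V$ and $U|_V=\re t+\|h\|^2/2$. Consider the fields
$$\xi_b=b\,\del_{h_1}-\bar b\,h_1\del_t\quad(b\in\C),\qquad i\del_t,\qquad ih_1\del_{h_1},$$
acting trivially on the factor $V'$. They are Killing fields near $\mu$-almost every point. They span a solvable algebra whose derived algebra contains the $\xi_b$ and $i\del_t=iP$. Solvable subalgebras of the compact algebra $\fg/\fn$ are abelian, so the $\xi_b$ and $iP$ are sections of $\mathcal N$. As $iP$ is globally defined, it lies in $\ft$. It is a Heisenberg element because $\xi_1+i\xi_i=-2h_1\del_t$.

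Conversely, let $\zeta$ be a Heisenberg element. By Proposition \ref{prop:t}, after passing to an iterate we have $F^*\zeta=d^{-1}\zeta$.

\textbf{Step 1: a formula for $u$.}
Let $Z$ be the space of holomorphic functions $h$ with $h\zeta\in\fn_\C$. For $h\in Z$ and $\nu\in\fn_\C$ we have $(\nu h)\zeta=[\nu,h\zeta]\in\ft+i\ft$. Nonzero elements of $\ft+i\ft$ have no zero, by Lemma \ref{lemma:free}(2), so $\nu h$ is constant. It is zero for $\nu\in\ft$. In particular $h$ does not depend on $s$.

Let $\nu\mapsto\nu^\sharp$ be the conjugation of $\fn_\C$ with respect to $\fn$. Put
$$\nu_h=-i\,(h\zeta)^\sharp,\qquad\langle h,h'\rangle=\nu_{h'}h .$$
Applying $\sharp$ to the identity $[(h'\zeta)^\sharp,h\zeta]=i\langle h,h'\rangle\zeta$ shows that this form is Hermitian. Its kernel contains the constants. Suppose that $\langle h,h\rangle=0$ and $h(0)=0$, and write $h\zeta=\xi+i\eta$ with $\xi,\eta\in\fn$. Then $\xi$ and $\eta$ commute, so $h=0$ by Lemma \ref{lemma:free}(2). The form is thus definite on $Z/\C$. Changing the sign of $\zeta$, we may assume that it is positive.

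Let $h=(h_1,\ldots,h_m)$ represent an orthonormal basis of $Z/\C$, and put $\del_j=\nu_{h_j}$. The fields $\del_j$ are complete and satisfy $\del_jh_l=\delta_{jl}$. They commute, since the fields $h_j\zeta$ do. Their flows identify $X$ with $\C^m\times X_0$, where $X_0=\{h=0\}$, and $\zeta$ acts on the second factor only. Put $\vartheta=-i\zeta$; as a matrix, it is diagonalizable with real eigenvalues. For $b\in\C^m$ the field
$$\sum_j\big(b_j\del_j+(b_j\del_j)^\sharp\big)=\sum_j\big(b_j\del_j-\bar b_jh_j\vartheta\big)$$
belongs to $\fn$. Its flow at time $1$ takes $(0,y)$ to $(b,e^{-\|b\|^2\vartheta/2}y)$. Therefore
\begin{equation}\label{eq:u}
u(h,y)=U\big(e^{\|h\|^2\vartheta/2}\,\varphi(0,y)\big).
\end{equation}
This holds for every choice of additive constants in the $h_j$, and for every positive multiple of $\zeta$.

By Lemma \ref{lemma:normal}, $u(\cdot,y)$ is not bounded above. So $\vartheta$ has a positive eigenvalue, and we rescale $\zeta$ to make the largest eigenvalue equal to $1$. Let $V$ be its eigenspace, $V'$ the sum of the other eigenspaces, and $P=\lim_{t\to+\infty}e^{-t}e^{t\vartheta}$ the projection onto $V$. From
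\begin{equation}\label{eq:Ftheta}
F\circ e^{t\vartheta}=e^{d\cdot t\vartheta}\circ F
\end{equation}
we get $F\circ P=P\circ F$. Let $f_V$ be the restriction of $f$ to $\pr(V)$ and let $T_V$ be its Green current.

\textbf{Step 2: $f_V$ is a Latt\`es map.}
Deck germs fix $\zeta$ and preserve $\fn$, so they act on $Z/\C$ by isometries. Hence $\frac12\ddc\|h\|^2$ descends to a nonzero smooth closed form $\omega\geq0$ on $\Omega$. In the same way $\Lambda^*$ multiplies the Hermitian form by $d$, so $f^*\omega=d\cdot\omega$ where both sides are defined.

Define the current $S$ on $\pr^k$ by $\pi^*S=\ddc(U\circ P)$. In \eqref{eq:u}, replace $y$ by $e^{t\vartheta}y$, subtract $t$, and let $t\to+\infty$. We find
$$U(P\varphi(h,y))=\tfrac12\|h\|^2+U(P\varphi(0,y)),$$
so $\omega\leq S$ on $\Omega$. In particular $S$ is not carried by a hyperplane, and $\dim V\geq2$. Outside $\pr(V')$ we have $S=\bar P^*T_V$, where $\bar P$ is the linear projection onto $\pr(V)$. Thus $S$ gives no mass to hypersurfaces.

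By the Skoda--El Mir theorem, $\omega$ extends by zero to a positive closed current on $\pr^k$, still bounded by $S$. Its contraction with any field tangent to the fibers of $\bar P$ is therefore zero. These fibers are connected, so $\omega=\bar P^*R$ for a positive closed current $R\leq T_V$. The potentials of $R$ and of $T_V-R$ are p.s.h.\ with continuous sum, so they are continuous. The relation $f_V^*R=d\cdot R$ holds on a Zariski open set, hence everywhere. It follows that $R=cT_V$, that is,
\begin{equation}\label{eq:omega}
\omega=cS\quad\text{for some }c>0.
\end{equation}
So $T_V$ is smooth on a Zariski open set. That set has full measure for the Green measure of $f_V$, so $T_V$ is strictly positive somewhere on it. By Theorem \ref{thm:BL}, $f_V$ is a Latt\`es map.

\textbf{Step 3: $\vartheta=P$.}
Suppose that $\vartheta v=\lambda v$ with $0\neq v\in V'$ and $\lambda\neq0$. Then $U(e^{t\vartheta}v)=U(v)+\lambda t$. For $v'$ in a small open cone $C$ around $v$, the slopes of the convex function $t\mapsto U(e^{t\vartheta}v')$ on $[0,1]$ therefore lie between $\lambda/2$ and $2\lambda$. Let $x\in\varphi^{-1}(C)$, and normalize $h$ by $h(x)=0$. By \eqref{eq:u}, near $x$ the difference $u(h,y)-u(0,y)$ lies between $\lambda\|h\|^2/4$ and $\lambda\|h\|^2$. The maximum principle excludes $\lambda<0$.

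If $\lambda>0$, then near $x$ the function $u-\lambda\|h\|^2/4$ is bounded below by the p.s.h.\ function $u(0,y)$, with equality at $x$. So it satisfies the sub-mean inequality on small discs centered at $x$. Changing the normalization of $h$ only adds a pluriharmonic term, so this function is p.s.h.\ on $\varphi^{-1}(C)$. With \eqref{eq:omega} we get $T\geq\frac12c\lambda S$ on $\pi(C)\cap\Omega$, hence on $\pi(C)$. This is impossible, since $S$ has a positive Lelong number at $\pi(v)$ and $T$ has continuous potentials.

Thus $\vartheta=P$. Letting $t\to-\infty$ in \eqref{eq:Ftheta} gives $F\circ(1-P)=(1-P)\circ F$, so $F$ splits along $V\oplus V'$.
\end{proof}

\begin{theorem}\label{thm:decomposition}
An endomorphism $f$ of degree at least $2$ has finitely many Latt\`es summands $V_1,\ldots,V_r$, and they depend only on $U$. They fit into a decomposition \eqref{eq:decomposition} along which every $G\in\mathcal S$ splits. The restriction of $f$ to $\pr(W)$ has no Latt\`es summand.
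\end{theorem}

\begin{proof}
The projections in Proposition \ref{prop:heisenberg} depend only on $U$. They commute because $\ft$ is abelian, so they are finite in number. Call them $P_1,\ldots,P_r$, with images $V_1,\ldots,V_r$.

Suppose that $P_j|_{V_i}$ is neither zero nor the identity. Since $U=\max\{U\circ P_j,U\circ(1-P_j)\}$, we have $U=U\circ P_j$ on a nonempty open subset of $V_i$. The current $T_{V_i}$ is degenerate there, contrary to Theorem \ref{thm:BL}. So $P_jP_i$ equals $0$ or $P_i$, and by symmetry it equals $0$ or $P_j$. Hence $P_iP_j=0$ for $i\neq j$. This gives \eqref{eq:decomposition}, where $W$ is the image of $P_0=\prod_j(1-P_j)$.

Let $G\in\mathcal S$. Since $G^*$ permutes the lines $\R\, iP_j$, equation \eqref{eq:equivariance} gives $G\circ e^{tP_j}=e^{c_jtP_{j'}}\circ G$ for a permutation $j\mapsto j'$. Evaluating on $V_j$ shows that $c_j=d_g$. Letting $t\to\pm\infty$, we get $G\circ P_j=P_{j'}\circ G$ and $G\circ(1-P_j)=(1-P_{j'})\circ G$. Hence $G\circ P_0=P_0\circ G$ and $G=\sum_{j=0}^rG\circ P_j$, so $G$ splits. Finally, a Latt\`es summand of $f|_{\pr(W)}$ would be a Latt\`es summand of $f$ contained in $W$.
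\end{proof}

\section{Maps without Latt\`es summands}\label{sec:nosummand}

In this section we assume that $f$ has no Latt\`es summand. Put $\fa=\fn/[\fn,\fn]$. By Proposition \ref{prop:heisenberg} and Lemma \ref{lemma:complexreflection}, every reflection satisfies $\dim\fm_\tau\leq1$. Together with Proposition \ref{prop:t} this gives:
\begin{itemize}
\item[$(\star)$] The action of $\Pi$ on $\fn$ is generated by elements $\beta$ such that $(\beta-1)\fn$ is a real line that injects into $\fa$.
\end{itemize}
The injectivity holds because $\beta$ has finite order and fixes $[\fn,\fn]$.

The group $N=\exp\fn$ acts freely on $X$, by Lemma \ref{lemma:free}. Consider the discrete group
$$\Gamma=\{\gamma\in N\rtimes K:\ \varphi\circ\gamma=\varphi\}.$$
The map $\Lambda$ normalizes $N$ and $K$, and $\Lambda\Gamma\Lambda^{-1}\subset\Gamma$.

\begin{lemma}\label{lemma:finiteindex}
The subgroup $\Gamma\cap N$ has finite index in $\Gamma$.
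\end{lemma}

\begin{proof}
Let $A$ be the identity component of the closure of the image of $\Gamma$ in $K$. Since $\Gamma$ is discrete and $N$ is connected, solvable and normal, Auslander's theorem \cite[Theorem 8.24]{raghunathan} says that $A$ is solvable. So $A$ is a torus. It acts faithfully on $T_0X$, and conjugation by $\Lambda$ preserves $A$ and permutes the characters of this action. Hence some power $\alpha$ of this conjugation is trivial on $A$.

Let $N'$ be the smallest closed connected subgroup of $N$ containing $\Gamma\cap N$. Then $\alpha(N')=N'$, and $\Gamma\cap N$ is cocompact in $N'$ \cite[Chapter II]{raghunathan}. The group $\Gamma_0=\Gamma\cap NA$ has finite index in $\Gamma$. For $\gamma=\nu a\in\Gamma_0$, with $\nu\in N$ and $a\in A$, we have $\alpha(\nu)\nu^{-1}=\alpha(\gamma)\gamma^{-1}\in N'$. So $N'\nu=N'\alpha^{-n}(\nu)$ for all $n$. As $\alpha^{-n}(\nu)\to1$, we get $\nu\in N'$. Thus $\Gamma_0\subset N'A$, and every coset of $\Gamma\cap N$ in $\Gamma_0$ meets a fixed compact set. By discreteness there are finitely many cosets.
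\end{proof}

\subsection{Dependent degrees}
Let $K_1\subset K$ be the semigroup of all the maps $\Lambda^{-j}\Lambda_G$, where $j\geq0$ and $G$ is a lift of degree $d^j$ as in Lemma \ref{lemma:liftG}.

\begin{proposition}\label{prop:finite}
The semigroup $K_1$ is finite.
\end{proposition}

\begin{proof}
The closure of $K_1$ is a compact group. We must show that its identity component $K_2$ is trivial. Note that $K_1\cap K_2$ is dense in $K_2$.

Take $\sigma=\Lambda^{-j}\Lambda_G\in K_1\cap K_2$, and write $\sigma=e^\kappa$ with $\kappa\in\fk$. The set of $\kappa'\in\fg$ satisfying
$$F^j\circ\varphi\circ e^{\kappa'}=G\circ\varphi$$
contains $\kappa$. By \eqref{eq:deck} it is invariant under deck germs, hence under $\Pi$. So for $\beta\in\Pi$ we have $\varphi\circ\Lambda^je^{\beta\kappa}=\varphi\circ\Lambda_G$, that is,
$$\Lambda^j\,e^{\beta\kappa}\sigma^{-1}\,\Lambda^{-j}\in\Gamma.$$

Now consider the actions on $\fa$. The group $N$ acts trivially. By Lemma \ref{lemma:finiteindex}, $\Gamma$ acts through a finite group $\overline\Gamma$, which is normalized by $\Lambda$. The map $e^{\beta\kappa}$ acts as $\beta\sigma\beta^{-1}$. Hence $\beta\sigma\beta^{-1}\sigma^{-1}\in\overline\Gamma$ for all $\sigma\in K_1\cap K_2$, and by density for all $\sigma\in K_2$. Since $K_2$ is connected, it commutes with $\Pi$ on $\fa$.

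Let $\beta$ be a generator as in $(\star)$. The compact connected group $K_2$ preserves the line $(\beta-1)\fa$, so it fixes it pointwise. For $\kappa$ in the Lie algebra of $K_2$ and $\nu\in\fn$, it follows that $(\beta-1)[\kappa,\nu]$ is zero in $\fa$. By $(\star)$ it is zero in $\fn$. Thus $[\kappa,\fn]\subset\ft$. By Proposition \ref{prop:t}(3), $K_1$ acts on $\ft$ through a finite group, so $[\kappa,\ft]=0$. Hence $\kappa$ acts nilpotently on $\fn$, and $\kappa=0$ by Proposition \ref{prop:killing}.
\end{proof}

\begin{corollary}\label{cor:dependent}
Let $G$ be a lift of degree at least $2$ commuting with $F$. If the degrees are dependent, then $F$ and $G$ have a common iterate.
\end{corollary}

\begin{proof}
We may assume that the degrees are equal. The map $F\circ G$ has Green function $U$, so it has no Latt\`es summand, and we apply the above constructions to it. By Lemma \ref{lemma:commuting}, after replacing $F$ and $G$ by their $n$-th iterates, both fix $\hat p$. They are locally invertible there, since their composition is. Then $\Lambda=\Lambda_F\Lambda_G$, and $\Lambda_G^{-1}\Lambda_F=\Lambda^{-1}\Lambda_{F^2}$ belongs to $K_1$. It has finite order $m$, so $F^m=G^m$.
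\end{proof}

\subsection{Independent degrees}
The first step of the next proof follows the idea of \cite{ds:permutables}.

\begin{proposition}\label{prop:independent}
Let $G$ be a lift of degree at least $2$ commuting with $F$. If the degrees are independent, then all the elements of $\mathcal S$ are monomial quotients, through the same map $\Theta$.
\end{proposition}

\begin{proof}
As above, we apply our constructions to $F\circ G$, whose degree we now call $d$, and we assume that $F$ and $G$ fix $\hat p$. Put $\Sigma=J^*\cap\{u=0\}$. This set is invariant under $N$ and $\mathcal D$.

\textbf{Step 1: $\Sigma=N\cdot0$.}
The image of $c:\mathcal D\to\R_{>0}$ is closed by Corollary \ref{cor:proper}. It contains the two independent degrees, so $c$ is onto. Hence there is a one-parameter subgroup $e^{t\delta}$ of $\mathcal D$ with $c(e^{t\delta})=e^t$. It is contained in the product of $\{\Lambda^n\}_{n\in\Z}$ with a compact set, so $e^{t\delta}x\to0$ as $t\to-\infty$.

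The same argument applies at any repelling periodic point $q\in J$ of $f\circ g$. It gives a germ $\delta_q$ vanishing at a periodic point $\hat q$ over $q$, whose real flow multiplies $U$ and the Euler field by $e^t$. Let $x$ be a regular point with $\varphi(x)=\hat q$. Then $\delta-\varphi^*\delta_q$ is a Killing field near $x$, so $\delta(x)\in\fn(x)$ by Proposition \ref{prop:killing}. This property is invariant under the real flow of $i\del_s$, so by density it holds on all of $\Sigma$. Thus, for $x\in\Sigma$, the curve $e^{t\delta}x$ stays in the orbit $N\cdot x$. For $t$ near $-\infty$ it lies in a single plaque of a chart at $0$ of the foliation by $N$-orbits. This plaque contains $0$, so $x\in N\cdot0$.

\textbf{Step 2: $N$ is a group of translations.}
The orbit of $0$ under the unipotent group $\exp\fn_\C$ is Zariski closed. It contains $J^*$, so it equals $X$. The isotropy algebras $\fc_x=\{\nu\in\fn_\C:\nu(x)=0\}$ are therefore conjugate, and they have the same image $\overline\fc$ in $\fa\otimes\C$. This image is invariant under deck germs, hence under $\Pi$. It contains no nonzero real vector. Indeed, if $\xi+i\eta\in\fc_0$ with $\xi\in\fn$ and $\eta\in[\fn,\fn]$, then $\xi$ and $\eta$ commute and Lemma \ref{lemma:free}(2) applies. By $(\star)$, the generators of $\Pi$ must then fix $\overline\fc$ pointwise, and hence $\fc_0$ pointwise. So $\fc_0\subset\ft+i\ft$, and $\fc_0=0$ by Lemma \ref{lemma:free}(2).

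Thus $\fn_\C\simeq T_0X$, and the weights of $\fn$ are $-w_1,\ldots,-w_k,-1$. Lemma \ref{lemma:growth}(1) gives $w_j\leq1$. The measure $\hat\mu=\psi^*\mu\otimes\mathrm{Leb}(\im s)$ on $\Sigma$ is $N$-invariant, so it is a Haar measure. The map $\Lambda$ multiplies $\hat\mu$ by $d^{k+1}$, and it multiplies a Haar measure by $d^{1+\sum w_j}$. Hence all the $w_j$ equal $1$. So $\mathcal H$ consists of linear maps, and $\fn$ consists of constant fields and is a real form of $X$. Choose linear coordinates in which $N$ is the group of translations by $i\R^{k+1}$. By Lemma \ref{lemma:growth}(1), $d^{-1}\Lambda$ generates a relatively compact group, since its determinant has modulus one. It follows that $u(x)=O(1+\|\re x\|)$.

\textbf{Step 3: conclusion.}
Deck germs preserve $\fn$, so they are affine. They then preserve $u$, $\del_s$ and $\Sigma$ globally, so they belong to $\Gamma$. By Lemma \ref{lemma:finiteindex}, outside a null set, the fibers of $\varphi:\Sigma/(\Gamma\cap N)\to\{U=0\}$ have bounded cardinality. The measure $\hat\mu$ is the pull-back of a finite measure on $\{U=0\}$, so $\Gamma\cap N$ has finite covolume in $N$. We may therefore assume that $\Gamma\cap N=2\pi i\,\Z^{k+1}$. Then $\varphi=\Theta\circ\exp$ for a holomorphic map $\Theta$ on $(\C^*)^{k+1}$. By the bound on $u$, the components of $\Theta$ are Laurent polynomials. Its fibers are discrete, hence finite.

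Let $H\in\mathcal S$. At a generic point, a germ $\theta=\varphi^{-1}\circ H\circ\varphi$ preserves $\fn$, by Proposition \ref{prop:localsystem}. So $\theta$ is affine, and $\varphi\circ\theta=H\circ\varphi$ on $X$. This implies $\theta(\Gamma\cap N)\theta^{-1}\subset\Gamma\cap N$. Hence $\theta$ descends to a monomial map $M$ with $\Theta\circ M=H\circ\Theta$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lemma:commuting}, $F$ and $G$ belong to $\mathcal S$, so they split along the decomposition given by Theorem \ref{thm:decomposition}. An iterate of $F$ or $G$ that preserves $V_j$ has Green function $U|_{V_j}$ on that subspace. This is the Green function of a Latt\`es map, so (1) follows from Theorem \ref{thm:BL}.

The map $f|_{\pr(W)}$ has no Latt\`es summand. If $\dim W\geq2$, assertions (2) and (3) thus follow from Corollary \ref{cor:dependent} and Proposition \ref{prop:independent}, applied to $F|_W$ and $G|_W$. If $W=0$, there is nothing to prove. If $\dim W=1$, both restrictions are monomials, which gives (3). For (2), pass to iterates $aw^d$ and $bw^d$ of the same degree. They commute, so $(a/b)^{d-1}=1$, and their $(d-1)$-th iterates coincide.
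\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centralizer}]
Let $C(F)$ be the semigroup of lifts commuting with $F$. By Lemma \ref{lemma:commuting}, it maps onto the centralizer of $f$. By Proposition \ref{prop:independent}, the degree of every $G\in C(F)$ is a power of $d_0$, the smallest integer of which $d=d_f$ is a power. By Corollary \ref{cor:dependent}, we have $G^a=F^b$ for some $a\geq1$ and $b\geq0$; when $G$ is linear, apply the corollary to $F\circ G$. The element $F$ is central and surjective, so formally inverting it embeds $C(F)$ in a group $\mathcal C$.

Let $\hat p$ be a fixed point of some $F^n$ lying over a point given by Proposition \ref{prop:killing}. The group $\mathcal C$ acts on the finite set of fixed points of $F^n$, and the degree is a homomorphism $\mathcal C\to d_0^{\Z}$. The elements that fix $\hat p$ and have degree in $d^{n\Z}$ thus form a subgroup of finite index. This subgroup is $\mathcal C_0\times\langle F^n\rangle$, where $\mathcal C_0$ consists of its elements of degree $1$.

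An element of $\mathcal C_0$ has the form $F^{-nj}G$, with $G\in C(F)$ of degree $d^{nj}$ fixing $\hat p$. The relation $G^a=F^b$ shows that $G$ is locally invertible at $\hat p$. So $F^{-nj}G\mapsto\Lambda^{-j}\Lambda_G$ embeds $\mathcal C_0$ in the semigroup $K_1$ attached to $F^n$, which is finite by Proposition \ref{prop:finite}. Therefore $\mathcal C/\langle F\rangle$ is finite. In each class, choose the element $G_i\in C(F)$ of least degree. Every element of $C(F)$ is then of the form $G_i\circ F^m$ with $m\geq0$.
\end{proof}

\end{document}
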